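\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B (small subalgebras)}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem*{theoreme}{Theorem E}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\etB}{{}^{\eta}\mathcal{B}}
\newcommand{\Ser}{\mathrm{R}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\Ass}{Ass}

\title[Small subalgebras from one smooth point]{Small Subalgebras and Stillman's Conjecture\\ from One Smooth Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
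Ananyan and Hochster proved that $n$ forms of degree at most $d$ in a polynomial ring over an algebraically closed field lie in a subalgebra generated by a regular sequence of forms of degree at most $d$ whose length is bounded in terms of $n$, $d$ and $\eta$ alone, and for which every ideal generated by forms in the span of the sequence has a quotient satisfying Serre's condition $\Ser_\eta$. We give a short proof of this theorem, valid in all characteristics. The main step is to compare two homogeneous components of a single power series identity at a smooth point of a variety. It shows that $n$ forms are an $\Ser_\eta$-sequence whenever every nontrivial combination of those of degree $i$ has strength at least $(i-1)(n+\eta)$, for every $i$. Stillman's conjecture and uniform bounds for primary decompositions of ideals follow.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

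In all that follows $K$ is a field and $R=K[x_1,\ldots,x_N]$ has the standard grading. Except in Theorem~C, the field is algebraically closed. Its characteristic is arbitrary. Stillman asked whether the projective dimension of an ideal of $R$ generated by $n$ forms of degree at most $d$ has a bound that does not involve $N$ \cite[Problem 3.14]{PS}. Ananyan and Hochster \cite{AH} showed that it does, by proving the much stronger small subalgebra theorem, which is Theorem~B below. We give a new and direct proof of that theorem.

The proof in \cite{AH} is a simultaneous induction on six theorems. It passes through heights of ideals of minors, factoriality of complete intersections, and bounds for primary decomposition. Caviglia, Liang and Meng \cite{CLM} made this induction explicit. Erman, Sam and Snowden \cite{ESS} obtained small subalgebras more efficiently, by showing with Hasse derivations that a graded ultraproduct of polynomial rings is a polynomial ring, and then comparing codimensions in the ultraproduct and in its factors. A second proof of Stillman's conjecture in \cite{ESS}, and the proof of Draisma, Laso\'n and Leykin \cite{DLL}, rest on Draisma's Noetherianity theorem \cite{Dr}. The argument here uses none of these tools, and it does not distinguish between characteristics. The earlier work closest to it is that of Kazhdan, Lampert and Polishchuk \cite{KLP}; see Discussion~\ref{credit}.

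Our terminology is that of \cite{AH}. A nonzero form of degree $e\geq 1$ has a $k$-{\it collapse} if it is a sum of at most $k$ products $GH$, where $G$ and $H$ are forms of positive degrees adding up to $e$. Otherwise it is $k$-{\it strong}, or has {\it strength at least} $k$. In particular, a nonzero linear form is $k$-strong for all $k$. The {\it leading form} of a nonzero polynomial is its homogeneous component of largest degree.

A Noetherian ring satisfies $\Ser_\eta$ if its localizations at primes of height at most $\eta$ are regular. By an $\Ser_\eta$-{\it sequence} we mean a regular sequence in $R$ such that the quotient by each initial segment satisfies $\Ser_\eta$. The letters $n$, $d$, $\eta$ denote positive integers. A function of several integers is {\it ascending} if it is nondecreasing in each of them.

The first result gives parts (a) and (b) of \cite[Theorem A]{AH} with explicit thresholds.

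\begin{theorema}
\begin{enumerate}[(a)]
\item If $F$ is a $(d-1)(\eta+1)$-strong form of degree $d$, then $R/FR$ satisfies $\Ser_\eta$.
\item Let $V=V_1\oplus\cdots\oplus V_d$ be a graded $K$-subspace of $R$ of dimension at most $n$. If for all $i$ the nonzero elements of $V_i$ are $(i-1)(n-1)$-strong, then any linearly independent forms in $V$ are a regular sequence. If for all $i$ they are $(i-1)(n+\eta)$-strong, then any linearly independent forms in $V$ are an $\Ser_\eta$-sequence.
\end{enumerate}
\end{theorema}

\begin{remark}
For quadrics, the threshold $n-1$ for a regular sequence agrees with the one in \cite[Theorem 4.20]{AH2}. It cannot be lowered: for $n\geq 2$, the $n$ quadrics $\sum_{k=1}^{n-1}x_ky_{jk}$, $1\leq j\leq n$, generate an ideal of height less than $n$, and all their nontrivial linear combinations are $(n-2)$-strong. For general $d$, the thresholds obtained in \cite{CLM} are expressed with Knuth arrows.
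\end{remark}

The main theorem is the following, which is \cite[Theorem B and Corollary B]{AH}.

\begin{theoremb}
There is an integer $\etB(n,d)$, ascending in $n$, $d$, $\eta$ and independent of $K$ and $N$, for which the following holds. Every graded $K$-subspace $V=V_1\oplus\cdots\oplus V_d$ of $R$ of dimension at most $n$ lies in a subalgebra $K[G_1,\ldots,G_s]$ such that
\begin{enumerate}[(a)]
\item $s\leq\etB(n,d)$, and $G_1,\ldots,G_s$ is a regular sequence of forms of positive degree at most $d$;
\item any linearly independent forms in the $K$-span of $G_1,\ldots,G_s$ are an $\Ser_\eta$-sequence.
\end{enumerate}
In particular, $R/J$ satisfies $\Ser_\eta$ for every ideal $J$ generated by forms in that span.
\end{theoremb}

An explicit recursion for $\etB(n,d)$ is given in \S\ref{bound}. We also derive three further results of \cite{AH}. The first contains Stillman's conjecture. The polynomials in Theorems C and D need not be homogeneous.

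\begin{theoremc}
Let $K$ be any field. The cokernel of an $m\times n$ matrix over $R$ with entries of degree at most $d$ has projective dimension at most ${}^{1}\mathcal{B}(mnd,d)$.
\end{theoremc}

\begin{theoremd}
Every proper ideal of $R$ generated by $n$ polynomials of degree at most $d$ has an irredundant primary decomposition in which the following are bounded in terms of $n$ and $d$ alone: the number of components, the number and degrees of generators of each component and of its radical, and the least power of the radical that lies in the component.
\end{theoremd}

\begin{theoreme}
If $F$ is a $(d-1)(h+1)$-strong form of degree $d$, then no ideal generated by $h$ forms of positive degree contains all the partial derivatives of $F$.
\end{theoreme}

\begin{remark}
Theorem E is an explicit version of \cite[Theorem F]{AH}, and Theorem D is the case of ideals in \cite[Theorem D(b)]{AH}. The remaining bounds for modules in \cite[Theorems D and E]{AH} are deduced there from Theorem B and from results in a fixed number of variables, and we do not repeat those deductions. Nor do we reprove \cite[Theorem A(c)]{AH}, which is a recipe for making thresholds for part (b) out of thresholds for part (a). The explicit thresholds above take its place.
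\end{remark}

\begin{discussion}\label{credit}
The device of expanding local equations of a variety at a smooth point, and using their homogeneous components to produce a collapse, is taken from \cite[\S2.3]{KLP}. Related arguments appear in the work of Schmidt \cite{Sch} and of Cohen and Moshkovitz \cite{CM}. It is shown in \cite{KLP} that a form of degree $d$ whose singular locus has codimension $c$ in affine space has a $(d-1)c$-collapse, provided the characteristic does not divide $d$. There is a version for several forms of one degree. For forms of different degrees, \cite{KLP} assumes that the characteristic does not divide $d!$ and invokes \cite[Theorem A(c)]{AH}.

Two observations are added here. First, when the expansion is applied to the polynomial itself, the vanishing of its gradient at the one chosen point removes exactly the terms that are not products of forms of positive degree. This needs no hypothesis on the characteristic. Second, the polynomial need not be homogeneous, because translation preserves leading forms. Several forms of different degrees can therefore be treated by taking one linear relation among their gradients at that point.
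\end{discussion}

The paper is arranged as follows. The new argument consists of Theorems~\ref{point} and~\ref{local}. The rest of \S\ref{prelim} concerns extension of ideals from a subalgebra and is used only for Theorems C and D. In \S\ref{bound} we bound the familiar process of replacing a form by the factors in a collapse. The main theorems are deduced in \S\ref{proofs}. Thus the whole proof of Theorem B is made up of Theorems~\ref{point} and~\ref{local}, Proposition~\ref{regularize}, and the first two proofs in \S\ref{proofs}.

\section{Preliminary results}\label{prelim}

For a prime $P$ of $R$, let $\cV(P)\subseteq K^N$ be its zero set. A point $p\in\cV(P)$, with maximal ideal $\fm$, is {\it smooth} if $(R/P)_\fm$ is regular. The gradient at $p$ identifies $\fm/\fm^2$ with $K^N$. We use two textbook facts.
\begin{enumerate}[(i)]
\item Since $K$ is algebraically closed, $\cV(P)$ has a smooth point \cite[Theorem I.5.3]{Ha}.
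\item If $r$ elements of the maximal ideal $\mathfrak n$ of a regular local ring are linearly independent modulo $\mathfrak n^2$, they generate a prime of height $r$ with regular quotient. Conversely, every prime of height $r$ with regular quotient is generated by $r$ such elements \cite[\S2.2]{BH}.
\end{enumerate}

\begin{theorem}\label{point}
Let $P$ be a prime of $R$ of height $c$, and let $p$ be a smooth point of $\cV(P)$. Let $f\in P$ be a nonzero polynomial of degree $e$, not necessarily homogeneous, whose gradient vanishes at $p$. Then the leading form of $f$ has an $(e-1)c$-collapse.
\end{theorem}

\begin{proof}
A translation does not change the leading form of $f$, so we may assume that $p=0$ and $\fm=(x_1,\ldots,x_N)$. Regard $R_\fm$ as a subring of $K[[x_1,\ldots,x_N]]$, and write $u^{(k)}$ for the homogeneous component of degree $k$ of a power series $u$.

By (ii), $PR_\fm$ has generators $g_1,\ldots,g_c$ with $g_j^{(0)}=0$ and with linearly independent linear parts $g_1^{(1)},\ldots,g_c^{(1)}$. Write
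\[
f=g_1h_1+\cdots+g_ch_c,\qquad h_j\in R_\fm .
\]
In degree $1$ this identity reads $0=\sum_j g_j^{(1)}h_j^{(0)}$, so every $h_j^{(0)}$ is zero. In degree $e$ it therefore reads
\[
f^{(e)}=\sum_{j=1}^{c}\ \sum_{k=1}^{e-1}g_j^{(k)}\,h_j^{(e-k)} .
\]
This is the required collapse.
\end{proof}

\begin{theorem}\label{local}
Let $V\subseteq R$ be spanned by $r$ linearly independent forms of positive degree. Suppose that for all $i$ the nonzero elements of $V_i$ are $(i-1)c$-strong. If $P\supseteq V$ is a prime of height at most $c$, then $\height P\geq r$ and $(R/VR)_P$ is regular.
\end{theorem}

\begin{proof}
Choose a smooth point $p$ of $\cV(P)$, with maximal ideal $\fm$. Suppose that some nonzero $f\in V$, of degree $e$, has zero gradient at $p$. Since $V$ is graded, the leading form of $f$ is a nonzero element of $V_e$. By Theorem~\ref{point} it has an $(e-1)c$-collapse, contrary to the hypothesis.

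Hence $V\to\fm/\fm^2$ is injective. By (ii), $VR_\fm$ is a prime of height $r$ and $R_\fm/VR_\fm$ is regular. Since $VR_\fm\subseteq PR_\fm$, we have $\height P\geq r$. The ring $(R/VR)_P$ is a localization of $R_\fm/VR_\fm$, so it is regular as well.
\end{proof}

\subsection*{Extending ideals from a subalgebra}
Part (a) of the next result is standard. Part (b) corresponds to the results on extension of primes in \cite[\S2]{AH}; we prove it by a leading term argument.

\begin{proposition}\label{extend}
Let $G_1,\ldots,G_s$ be a regular sequence of forms of positive degree in $R$. Put $S=K[G_1,\ldots,G_s]$ and $\ov R=R/(G_1,\ldots,G_s)R$.
\begin{enumerate}[(a)]
\item The $G_j$ are algebraically independent, and $R$ is a free $S$-module.
\item Suppose that $\ov R$ is a domain. If $P$ is a prime of $S$, then $PR$ is prime, and if $Q$ is $P$-primary, then $QR$ is $PR$-primary.
\end{enumerate}
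\end{proposition}

\begin{proof}
(a) Choose a graded subspace $W\subseteq R$ that maps isomorphically onto $\ov R$. Let $y_j$ be a variable of degree $\deg G_j$. The graded map $K[y_1,\ldots,y_s]\otimes_K W\to R$ given by $y_j\mapsto G_j$ and multiplication is onto, by induction on degree. Because the sequence is regular, the Hilbert series of $W$ is that of $R$ multiplied by $\prod_j(1-t^{\deg G_j})$. So the source and the target have the same Hilbert series, and the map is bijective.

(b) By (a), $R/PR=\bigoplus_k (S/P)\otimes_K W_k$. Define the top term of a nonzero element to be its nonzero component with the largest $k$, viewed in the ring $(S/P)\otimes_K\ov R$. This ring is a domain, being a tensor product of domains over an algebraically closed field.

If $w\in W_a$ and $w'\in W_b$, then $ww'$ is congruent, modulo $\sum_{k<a+b}SW_k$, to the element of $W_{a+b}$ that has the same image in $\ov R$. Hence, if $u,v\in R/PR$ have top terms of indices $a$ and $b$, the component of $uv$ of index $a+b$ is the product of those top terms. This product is nonzero, so $PR$ is prime.

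Finally, since $R$ is flat over $S$, the set $\Ass_R(R/QR)$ is the union of the sets $\Ass_R(R/P'R)$ for $P'\in\Ass_S(S/Q)$ \cite[Theorem 23.2]{Ma}. It therefore equals $\{PR\}$.
\end{proof}

\section{Bounding the number of forms produced by repeated collapses}\label{bound}

The procedure in this section is the one used in \cite[\S4]{AH}. Procedures of the same kind, known as regularization, occur earlier in \cite{Sch} and \cite{GT}. We include the proof, with an explicit count.

Fix $d$ and $\eta$. Define functions on the nonnegative integers by
\[
g(m)=2d(m+\eta),\qquad T_1(m)=m,\qquad T_i(m)=(T_{i-1}\circ g)^{m+1}(m)\quad(i\geq 2),
\]
where the exponent denotes iteration. Induction on $i$ shows that $T_i(m)\geq m$, and that $T_i(m)$ is nondecreasing in each of $m$, $i$, $d$ and $\eta$. Hence
\[
\etB(n,d):=T_d(n)
\]
is ascending in $n$, $d$ and $\eta$.

\begin{proposition}\label{regularize}
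Let $V=V_1\oplus\cdots\oplus V_d$ be a graded subspace of $R$ of dimension at most $n$. Then there is a graded subspace $U=U_1\oplus\cdots\oplus U_d$, of dimension $s\leq\etB(n,d)$, such that $V\subseteq K[U]$ and, for all $i$, the nonzero elements of $U_i$ are $(i-1)(s+\eta)$-strong.
\end{proposition}

\begin{proof}
Suppose that $V$ has dimension $m$ and that some nonzero $F\in V_i$ has an $(i-1)(m+\eta)$-collapse; necessarily $i\geq 2$. Let $V'$ be spanned by a graded complement of $KF$ in $V$ together with the factors in this collapse. We call the passage from $V$ to $V'$ a {\it step of degree $i$}. It leaves $V_j$ unchanged for $j>i$ and lowers $\dim V_i$ by one. Moreover,
\[
K[V]\subseteq K[V']\qquad\text{and}\qquad \dim V'\leq m+2(d-1)(m+\eta)\leq g(m).
\]

We claim that any sequence of steps of degree at most $i$, starting from a space of dimension at most $m$, is finite and ends at a space of dimension at most $T_i(m)$. For $i=1$ there are no steps. For $i\geq 2$, the dimension of the piece of degree $i$ drops at each step of degree $i$ and is unchanged by the others. So there are at most $m$ steps of degree $i$. They divide the remaining steps into at most $m+1$ runs, possibly empty, of steps of degree at most $i-1$. By induction on $i$, each run is finite. Also, if the dimension is at most $t$ before a run and the step of degree $i$ preceding it (if there is one), then it is at most $T_{i-1}(g(t))$ afterwards. Applying this at most $m+1$ times proves the claim.

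Now start from the given $V$ and perform steps for as long as possible. By the claim with $i=d$, we stop at a space $U$ of dimension at most $T_d(n)$. That no step can be applied to $U$ is precisely the asserted strength condition.
\end{proof}

\section{The proofs of Theorems A, B, C, D and E}\label{proofs}

\begin{proof}[Proof of Theorem A]
Part (a) is the case $n=1$ of part (b). For (b), let $F_1,\ldots,F_r$ be linearly independent forms in $V$, and put $I_t=(F_1,\ldots,F_t)R$ for $t\leq r\leq n$. The span of $F_1,\ldots,F_t$ inherits the strength hypothesis from $V$.

Under the first hypothesis, Theorem~\ref{local} with $c=n-1$ shows that no prime of height less than $t$ contains $I_t$. Thus each $I_t$ has height $t$. By Macaulay's unmixedness theorem, all associated primes of $I_t$ have height $t$, so for $t<r$ none of them contains $F_{t+1}$. The sequence is therefore regular.

The second hypothesis implies the first. Let $P/I_t$ be a prime of $R/I_t$ of height at most $\eta$. Since all minimal primes of $I_t$ have height $t$, we have $\height P\leq t+\eta\leq n+\eta$. By Theorem~\ref{local} with $c=n+\eta$, the ring $(R/I_t)_P$ is regular. Hence $R/I_t$ satisfies $\Ser_\eta$.
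\end{proof}

\begin{proof}[Proof of Theorem B]
Take $U$ as in Proposition~\ref{regularize}, and let $G_1,\ldots,G_s$ be a basis of $U$ consisting of forms. Then $V\subseteq K[G_1,\ldots,G_s]$ and $s\leq\etB(n,d)$. Theorem A(b), applied to $U$ with $s$ in place of $n$, shows that any linearly independent forms in $U$ are an $\Ser_\eta$-sequence. This gives (a) and (b). The last assertion follows because $J$ is generated by a linearly independent set of forms in $U$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Extension of the base field is faithfully flat and preserves the projective dimension of a finitely generated module, so we may assume that $K$ is algebraically closed. The entries of the matrix have at most $mnd$ homogeneous components of positive degree. By Theorem B, the entries lie in a subalgebra $S$ generated by a regular sequence of $s\leq{}^1\mathcal B(mnd,d)$ forms. By Proposition~\ref{extend}(a), $S$ is a polynomial ring in $s$ variables and $R$ is free over $S$. Hilbert's syzygy theorem gives a projective resolution of length at most $s$ for the cokernel of the matrix over $S$. Tensoring it with $R$ resolves the cokernel over $R$.
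\end{proof}

\begin{proof}[Proof of Theorem D]
We use the classical bounds in a fixed number of variables \cite{Se}, \cite[\S2]{DS}. They provide an integer $E=E(s,d)$, independent of $K$, such that every proper ideal of $K[y_1,\ldots,y_s]$ generated in degree at most $d$ has an irredundant primary decomposition with these properties: there are at most $E$ components, each component and its radical are generated in degree at most $E$, and each component contains the $E$th power of its radical.

Apply Theorem B, with $\eta=1$, to the components of positive degree of the given generators. The generators then lie in $S=K[G_1,\ldots,G_s]$ with $s\leq{}^1\mathcal B(nd,d)$, and they have degree at most $d$ as polynomials in the $G_j$. The ring $R/(G_1,\ldots,G_s)R$ is Cohen--Macaulay and satisfies $\Ser_1$, so it is normal. Since it is graded with degree zero part $K$, it is a domain.

Choose a decomposition as above for the ideal that the generators span in $S$, and extend it to $R$. By faithful flatness and Proposition~\ref{extend}(b), the result is an irredundant primary decomposition of the given ideal. Each component and each radical has at most $\binom{s+E}{s}$ generators, of degree at most $dE$. The bound $E$ on the number of components and on the exponents is unchanged.
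\end{proof}

\begin{proof}[Proof of Theorem E]
Suppose that $h$ such forms exist. Together with $F$ they generate a proper ideal, which by Krull's height theorem lies in a prime $P$ of height at most $h+1$. The gradient of $F$ vanishes on $\cV(P)$, and in particular at a smooth point. By Theorem~\ref{point}, $F$ has a $(d-1)(h+1)$-collapse, a contradiction.
\end{proof}

\begin{thebibliography}{CLM}

\bibitem[AH]{AH} T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309; arXiv:1610.09268.

\bibitem[AH2]{AH2} T.~Ananyan and M.~Hochster, \emph{Strength conditions, small subalgebras, and Stillman bounds in degree $\leq 4$}, Trans. Amer. Math. Soc. \textbf{373} (2020), 4757--4806.

\bibitem[BH]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CLM]{CLM} G.~Caviglia, Y.~Liang and C.~Meng, \emph{Explicit Stillman bounds for all degrees}, arXiv:2507.19617.

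\bibitem[CM]{CM} A.~Cohen and G.~Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, arXiv:2102.10509.

\bibitem[Dr]{Dr} J.~Draisma, \emph{Topological Noetherianity of polynomial functors}, J. Amer. Math. Soc. \textbf{32} (2019), 691--707.

\bibitem[DLL]{DLL} J.~Draisma, M.~Laso\'n and A.~Leykin, \emph{Stillman's conjecture via generic initial ideals}, Comm. Algebra \textbf{47} (2019), 2384--2395.

\bibitem[DS]{DS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.

\bibitem[ESS]{ESS} D.~Erman, S.~V Sam and A.~Snowden, \emph{Big polynomial rings and Stillman's conjecture}, Invent. Math. \textbf{218} (2019), 413--439; arXiv:1801.09852.

\bibitem[GT]{GT} B.~Green and T.~Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. \textbf{4} (2009), no.~2, 1--36.

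\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem[KLP]{KLP} D.~Kazhdan, A.~Lampert and A.~Polishchuk, \emph{Schmidt rank and singularities}, arXiv:2104.10198.

\bibitem[Ma]{Ma} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[PS]{PS} I.~Peeva and M.~Stillman, \emph{Open problems on syzygies and Hilbert functions}, J. Commut. Algebra \textbf{1} (2009), 159--195.

\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem[Se]{Se} A.~Seidenberg, \emph{Constructions in algebra}, Trans. Amer. Math. Soc. \textbf{197} (1974), 273--313.

\end{thebibliography}

\end{document}
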